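\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{proof}{{\noindent\bf Proof.}}%
  {\nopagebreak\hspace*{\fill}$\Box$\medskip\medskip\par}
\newcommand{\Punkt}{\nopagebreak\hspace*{\fill}$\Box$}
\newcommand{\wb}{\overline}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\sub}{\subseteq}
\newcommand{\pow}[1]{\F_p[\![#1]\!]}
\newcommand{\laur}[1]{\F_{#1}(\!(t)\!)}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\begin{document}
\begin{center}
{\Large\bf Recognition of simple algebraic groups\\[2mm]
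over local fields by their contraction groups}\vspace{4mm}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}
\noindent
We characterize the simple algebraic groups over local fields, of any
characteristic, among all compactly generated, topologically simple, totally
disconnected, locally compact groups. The conditions involve only the two
contraction groups and the Levi factor of a single element. In positive
characteristic, the field is constructed from the endomorphisms of a module
which takes the place of the Lie algebra.\vspace{3mm}
\end{abstract}
{\footnotesize {\em Classification}:
22D05 (primary); 20E18, 20E32, 20G25\\[2.5mm]
{\em Key words}: totally disconnected group, contraction group, Levi factor,
simple group, algebraic group, local field, Hilbert's fifth problem,
pro-$p$-group, just infinite module}\vspace{5mm}

\begin{center}
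{\bf\Large Introduction}
\end{center}
An automorphism $\alpha$ of a totally disconnected, locally compact group~$G$
has a \emph{contraction group} and a \emph{Levi factor},
\begin{eqnarray*}
\con(\alpha)&:=&\{x\in G\colon \alpha^n(x)\to 1\mbox{ as }n\to\infty\},\\
\lev(\alpha)&:=&\{x\in G\colon \{\alpha^n(x)\colon n\in\Z\}
\mbox{ is relatively compact}\}.
\end{eqnarray*}
We write $\con(g)$ and $\lev(g)$ if $\alpha(x)=gxg^{-1}$. In a simple algebraic
group over a local field, $\con(g)$ and $\con(g^{-1})$ are the unipotent
radicals of two opposite parabolic subgroups, and in particular they are closed.
Gl\"ockner and Willis~\cite{GW1} showed that closedness has strong consequences
in general: a closed contraction group has a finite composition series with
known factors, and it is the direct product of a torsion group and finitely many
nilpotent $p$-adic Lie groups. This raises the question of what closed
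contraction groups reveal about the group in which they lie.

The question is of most interest for the class $\cS$ of non-discrete, compactly
generated, topologically simple, totally disconnected, locally compact groups.
Following~\cite{CaS}, we call $G\in\cS$ a \emph{simple algebraic group over the
local field~$\K$} if $G\cong{\bf H}(\K)/Z({\bf H}(\K))$ for an absolutely
simple, simply connected, isotropic $\K$-group~${\bf H}$. To single out these
groups by intrinsic properties is a non-archimedean form of Hilbert's fifth
problem. Many other members of~$\cS$ are known to have non-closed contraction
groups (see \cite{BRR}, \cite{CRW}). In the opposite direction, the known
results concern groups acting doubly transitively on the ends of a locally
finite tree, and they rest on the theory of Moufang sets. Such a group is
essentially algebraic if a hyperbolic element has a closed contraction group
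which is torsion-free (Caprace and De~Medts~\cite{CDM}) or abelian (Caprace and
Gr\"uninger~\cite{CaG}). For general $G\in\cS$, Caprace and
Stulemeijer~\cite{CaS} deduced from the work of Pink~\cite{Pin} that $G$ is
algebraic once an open subgroup is known to be linear.

We give criteria which apply to all of~$\cS$. They presuppose no geometry on
which $G$ acts, no field and no analytic structure. Say that a group $T$ of
automorphisms of~$U$ acts \emph{freely} if it acts freely on
$U\setminus\{1\}$. The main result concerns positive characteristic.\\[3mm]
{\bf Theorem A.}
\emph{For $G\in\cS$ and a prime $p$, the following are equivalent:}
\begin{itemize}
\item[(a)]
\emph{$G$ is a simple algebraic group over a local field of characteristic~$p$.}
\item[(b)]
\emph{There is $g\in G$ such that $\con(g)$ and $\con(g^{-1})$ are non-trivial
closed torsion groups, and the centre of $\lev(g)$ has a closed subgroup
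$T\cong\Z_p$ which acts freely on both of them by conjugation.}
\end{itemize}
The condition on $T$ reflects the fact that a Levi subgroup is the centralizer
of a torus. In characteristic zero, no such condition is needed.\\[3mm]
{\bf Theorem B.}
\emph{A group $G\in\cS$ is a simple algebraic group over a local field of
characteristic~$0$ if and only if $\con(g)$ and $\con(g^{-1})$ are non-trivial,
closed and torsion-free for some $g\in G$.}\\[3mm]
Theorem~B frees the characterization in \cite[Theorem~B]{CDM} from the tree, and
thus from the restriction to rank one. Its proof is short, because $p$-adic Lie
groups can be recognized group-theoretically. No comparable theory is available
for Theorem~A, where a linear representation has to be built from nothing but
the group. This is done by the next theorem, which requires neither simplicity
nor compact generation. A \emph{locally normal} subgroup is a compact subgroup
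with open normalizer.\\[3mm]
{\bf Theorem C.}
\emph{Let $G$ be a metrizable, totally disconnected, locally compact group
without non-trivial, virtually soluble, locally normal subgroups. Let
$\alpha\in\Aut(G)$ be such that $\con(\alpha)$ and $\con(\alpha^{-1})$ are
closed torsion groups, not both trivial. Assume that a closed subgroup
$T\cong\Z_p$ is fixed pointwise by~$\alpha$, centralizes an open subgroup of
$\lev(\alpha)$, and acts freely on both contraction groups. Then some compact,
open subgroup $K\leq G$ has a continuous representation
$K\to\GL_d(\laur{p})$ which is faithful on a non-trivial closed normal subgroup
of~$K$.}\\[3mm]
We do not know whether $T$ can be omitted from Theorem~A, and so that theorem
does not contain the result of~\cite{CaG}. Nor do we treat elements whose
contraction groups involve both torsion and torsion-free factors.\\[2.5mm]
{\bf Organization of the article.}
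Section~\ref{secprel} lists the results we quote.
Sections~\ref{secfree}--\ref{secfield} prove Theorem~C. We first measure how far
the elements of~$T$ move the points of a contraction group
(Section~\ref{secfree}) and deduce estimates for commutators in~$K$
(Section~\ref{seccomm}). In Section~\ref{secji} we find a finitely generated
normal pro-$p$-subgroup $S$ of~$K$ of slow growth. A limit of long sections of
the lower central series of~$S$ serves as a substitute for the Lie algebra
(Section~\ref{secmod}). In Section~\ref{secfield}, the action of~$T$ on the
highest weight vectors of this module provides the field of scalars.
Section~\ref{secglob} passes from $K$ to~$G$, and Theorems~A and~B are proved in
Section~\ref{secmain}.

\section{Preliminaries}\label{secprel}
We write $[x,y]=x^{-1}y^{-1}xy$. Inside a compact group, generated subgroups,
commutator subgroups and normal closures are always understood to be closed.
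Groups in~$\cS$ are metrizable, by the Kakutani--Kodaira Theorem.

The first proposition describes the tidy subgroups for an automorphism with
closed contraction group; see \cite[Section~3]{BaW}, in particular
Theorem~3.32 there.

\begin{prop}\label{cell}
Let $\alpha$ be an automorphism of a metrizable, totally disconnected, locally
compact group~$G$ such that $\con(\alpha)$ is closed. Then $\con(\alpha^{-1})$
is closed, the closed subgroup $\lev(\alpha)$ normalizes both contraction
groups, and the product map
$\con(\alpha)\times\lev(\alpha)\times\con(\alpha^{-1})\to G$ is injective.
There are arbitrarily small compact, open subgroups $K$ such that
\[
K=AMB,\qquad \alpha(A)\sub A,\qquad \alpha(M)=M,\qquad \alpha^{-1}(B)\sub B,
\]
where $A:=K\cap\con(\alpha)$, $M:=K\cap\lev(\alpha)$ and
$B:=K\cap\con(\alpha^{-1})$.\Punkt
\end{prop}

\begin{prop}\label{gw}
Let $\alpha$ be a contractive automorphism of a totally disconnected, locally
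compact group~$U$.
\begin{itemize}
\item[\rm(a)]
The length of a subnormal series of $\alpha$-stable closed subgroups without
repetitions is bounded {\rm\cite[Lemma~3.5]{GW1}}.
\item[\rm(b)]
If $U$ is non-abelian and has no $\alpha$-stable closed normal subgroup besides
$1$ and~$U$, then $U\cong F^{(-\N)}\times F^{\N_0}$ for a finite simple
group~$F$ {\rm\cite[Theorem~A]{GW1}}.
\item[\rm(c)]
If $U$ is torsion-free, then it is a direct product of $\alpha$-stable $p$-adic
Lie groups, for finitely many primes~$p$ {\rm\cite[Theorem~B]{GW1}}.
\item[\rm(d)]
If $U$ has an open pro-$p$-subgroup, then $U$ is nilpotent
{\rm\cite{GW2}}.\Punkt
\end{itemize}
\end{prop}

\begin{prop}\label{classS}
Let $G\in\cS$.
\begin{itemize}
\item[\rm(a)]
Every virtually soluble, locally normal subgroup of $G$ is trivial
{\rm\cite[Theorem~A]{CRW}}.
\item[\rm(b)]
If a compact, open subgroup of $G$ has a faithful, continuous,
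finite-dimensional representation over a local field~$\K$, then $G$ is a simple
algebraic group over a local field of the same characteristic as~$\K$
{\rm\cite[Corollary~1.3]{CaS}}.\Punkt
\end{itemize}
\end{prop}

For a finitely generated pro-$p$-group $S$, let $\gamma_n$ be the lower central
series, $\Phi(S)$ the Frattini subgroup, $I$ the augmentation ideal of
$\pow{S}$, and $D_n:=\{x\in S\colon x-1\in I^n\}$. Recall that
$S/\Phi(S)\cong I/I^2$, $\gamma_n\sub D_n$, $[D_i,D_j]\sub D_{i+j}$ and
$D_i^p\sub D_{pi}$ (see \cite[Chapters 11 and~12]{DMS}).

\begin{prop}\label{prop}
Let $S$ be a pro-$p$-group generated by $x_1,\ldots,x_l$.
\begin{itemize}
\item[\rm(a)]
Each element of $[S,S]$ has the form $[y_1,x_1]\cdots[y_l,x_l]$ with $y_i\in S$.
\item[\rm(b)]
If $\gamma_n\sub D_{n+1}$ for some $n$, then $S$ is a $p$-adic Lie group.
\item[\rm(c)]
A group of automorphisms which acts trivially on $S/\gamma_{r+1}$ acts trivially
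on $\gamma_k/\gamma_{k+r}$, for each~$k$.
\end{itemize}
\end{prop}
\begin{proof}
(a) follows from \cite[Lemma~1.23]{DMS} by compactness.

(b) This criterion is due to Lazard. We have $\gamma_j\sub D_{j+1}$ for all
$j\geq n$. If such a $j$ is prime to~$p$, then the formula
$D_j=\prod_{ip^h\geq j}\gamma_i^{p^h}$ gives $D_j=D_{j+1}$, and
\cite[Theorem~11.4]{DMS} applies.

(c) follows by induction on $k$ from the Three Subgroup Lemma.
\end{proof}

\section{Free actions on torsion contraction groups}\label{secfree}
In this section, $\alpha$ is a contractive automorphism of a totally
disconnected, locally compact torsion group~$U$. We assume that $T\cong\Z_p$
acts continuously and freely on~$U$, by automorphisms commuting with~$\alpha$.

Note that an abelian locally compact contraction group of prime exponent~$q$ is
a vector space over $\laur{q}$, with $t$ acting as the contractive automorphism.
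Being locally compact, it has finite dimension.

\begin{la}\label{series}
$U$ is nilpotent, and its compact subgroups are pro-$p$-groups. It has a central
series $1=U_0\leq\cdots\leq U_r=U$ of closed, topologically characteristic
subgroups whose factors $E_i:=U_i/U_{i-1}$ are finite-dimensional
$\laur{p}$-vector spaces. For $1\neq\tau\in T$, the linear map $\tau-1$ is
invertible on each~$E_i$.
\end{la}
\begin{proof}
We begin with a remark on an automorphism $\tau$ of a group~$H$ and a
$\tau$-stable normal subgroup~$N$. Put $\ell_\tau(x):=x^{-1}\tau(x)$ and assume
that $\ell_\tau(N)=N$. If $\ell_\tau(x)\in vN$, then
$xv\tau(x)^{-1}=\ell_\tau(y)$ for some $y\in N$, and thus $v=\ell_\tau(yx)$.
Hence $\tau$-fixed points of $H/N$ lift to fixed points of~$H$, and $\ell_\tau$
is surjective on~$H$ if it is so on~$H/N$.

Choose an open subgroup $T'\leq T$ and a subnormal series of~$U$ without
repetitions, consisting of closed subgroups stable under $\alpha$ and~$T'$, such
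that the series is as long as possible (Proposition~\ref{gw}\,(a)). We show,
from the bottom up, that each factor $E$ is abelian of exponent~$p$ and that
$\tau-1$ is bijective on~$E$ for $1\neq\tau\in T'$. By the remark and the
inductive hypothesis, $T'$ acts freely on~$E$.

If $E$ is abelian, then it has prime exponent~$q$, as the series cannot be
refined. Thus $T'$ embeds continuously in some $\GL_d(\laur{q})$. This group has
an open pro-$q$-subgroup, whence $q=p$. The linear map $\tau-1$ is injective and
therefore bijective.

Suppose that $E$ is not abelian. Then its commutator subgroup is dense. Let
$H_1,\ldots,H_k$ be distinct maximal $\alpha$-stable closed normal subgroups
of~$E$. For $j<k$, the image of $H_j$ in $E/H_k$ is dense, and hence so is the
image of $[H_1,\ldots,H_{k-1}]\sub H_1\cap\cdots\cap H_{k-1}$. The intersections
$H_1\cap\cdots\cap H_j$ thus decrease strictly, so $k$ is bounded. Consequently
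each such maximal subgroup is stable under an open subgroup of~$T'$, and is
trivial by the choice of the series. By Proposition~\ref{gw}\,(b),
$E\cong F^{(-\N)}\times F^{\N_0}$ with $F$ non-abelian and simple. The elements
with finite conjugacy class form a non-trivial, countable, $T'$-invariant
subgroup of~$E$. Countable orbits of a compact group are finite, and this
contradicts freeness.

It follows that the compact subgroups of $U$ are pro-$p$, so $U$ is nilpotent by
Proposition~\ref{gw}\,(d). Let $U_i/U_{i-1}$ consist of the central elements $x$
of $U/U_{i-1}$ with $x^p=1$. This series reaches~$U$, by
Proposition~\ref{gw}\,(a), and the last assertion follows from the remark as
before.
\end{proof}
Let $A\leq U$ be a compact, open, $T$-invariant subgroup with
$\alpha(A)\sub A$, and put $A_n:=\alpha^n(A)$. Let $m$ be a topological
generator of~$T$, and assume that $m$ acts trivially on the finite set $A/A_1$.
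We abbreviate
\[
m_a:=m^{p^a}\qquad\mbox{and}\qquad s:=m-1,
\]
so that $\pow{T}=\pow{s}$ and $m_a-1=s^{p^a}$. For a closed $T$-invariant
subgroup $Y\leq A$, let $Y_{(i)}$ be the image of $Y\cap U_i$ in~$E_i$. Then
$\Lambda_i:=A_{(i)}$ is an $\pow{t}$-lattice in~$E_i$, and
$(A_n)_{(i)}=t^n\Lambda_i$. As $s$ is invertible on~$E_i$, there is $c\in\N$
such that
\begin{equation}\label{lattice}
t^c\Lambda_i\;\sub\; s\Lambda_i\;\sub\; t\Lambda_i\qquad\mbox{for all $i$.}
\end{equation}
In particular, $\Lambda_i$ is a finitely generated $\pow{s}$-module. We define
$\rk(Y)\in\N_0$ as the sum of the ranks of the $\pow{s}$-modules~$Y_{(i)}$.

\begin{la}\label{estim}
There is $C\in\N$ such that the following holds for all $a\in\N_0$ and $n\in\N$.
\begin{itemize}
\item[\rm(a)]
$A_{Cp^a}$ lies in the subgroup generated by $\{x^{-1}m_a(x)\colon x\in A\}$.
\item[\rm(b)]
If $p^a\geq Cn$, then $m_a$ acts trivially on $A/A_n$.
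\item[\rm(c)]
If $Y\leq A$ is open and $T$-invariant, then $m$ has at most $C$ fixed points
on~$A/Y$.
\item[\rm(d)]
If $Y'\leq Y\leq A$ are closed and $T$-invariant and $\rk(Y')=\rk(Y)$, then $Y'$
has finite index in~$Y$.
\end{itemize}
\end{la}
\begin{proof}
(a) Put $h:=cp^a$. By (\ref{lattice}), $t^h\Lambda_i\sub(m_a-1)\Lambda_i$. Hence
each element of $A_{ih}\cap U_i$ has the form $x^{-1}m_a(x)\,z$ with
$x\in A_{(i-1)h}\cap U_i$ and $z\in A_{(i-1)h}\cap U_{i-1}$. By induction
on~$i$, any $C\geq rc$ will do.

For the other parts, let $Y'\leq Y\leq A$ be closed and $T$-invariant. Since
$E_i$ is a central factor, left translation makes each fibre of the map
\begin{equation}\label{fibre}
Y/Y'(Y\cap U_{i-1})\;\to\; Y/Y'(Y\cap U_i)
\end{equation}
a principal homogeneous space for $Y_{(i)}/Y'_{(i)}$, compatibly with the action
of~$T$. This gives~(d) at once.

(b) Apply (\ref{fibre}) to $A_n\leq A$, where $n\leq p^b$. By (\ref{lattice}),
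$m_b$ acts trivially on $\Lambda_i/t^n\Lambda_i$. If a power $\tau$ of $m_b$
acts trivially on the base of~(\ref{fibre}), it therefore acts on each fibre by
a translation, and $\tau^p$ acts trivially on the total space. So $m_{b+r}$ acts
trivially on $A/A_n$, and any $C\geq p^r$ will do.

(c) Apply (\ref{fibre}) to $Y\leq A$. The number of fixed points in a fibre is
at most the order of the kernel of $s$ on the finite group $\Lambda_i/Y_{(i)}$.
This equals the order of the cokernel, which is at most
$[\Lambda_i:s\Lambda_i]$. So any $C\geq\prod_i[\Lambda_i:s\Lambda_i]$ will do.
\end{proof}

\section{Commutator estimates}\label{seccomm}
{\bf From here to the end of Section~\ref{secfield}, we assume the hypotheses of
Theorem~C.}\\[2.5mm]
Choose $K=AMB$ as in Proposition~\ref{cell}, so small that $T$ centralizes~$M$.
Taking inverses, we also have $K=BMA$. For $n\in\N_0$, put $A_n:=\alpha^n(A)$
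and $B_n:=\alpha^{-n}(B)$. These groups are normalized by~$M$. By the
injectivity of the product map,
\[
Q_n:=K\cap\alpha^n(K)=A_nMB\qquad\mbox{and}\qquad
R_n:=K\cap\alpha^{-n}(K)=AMB_n ,
\]
and $Q_n\cap R_n=A_nMB_n$. We also use the closed subgroup $P:=MB$.

After replacing $T$ with an open subgroup, we may assume that $T\sub K$, whence
$T\sub Z(M)$, and that a generator $m$ of~$T$ acts trivially on $A/A_1$ and
$B/B_1$. Section~\ref{secfree} now applies to $A$ and to~$B$. Both are nilpotent
pro-$p$-groups, and we fix a constant~$C$ for which Lemma~\ref{estim} holds for
both. Replacing $\alpha$ with $\alpha^{-1}$ exchanges $A_n$ with~$B_n$ and $Q_n$
with~$R_n$; we refer to this as symmetry.

Let $N_a$ be the normal closure of $m_a$ in~$K$.

\begin{la}\label{sandwich}
$A_{Cp^a}\cup B_{Cp^a}\sub N_a$. If $p^a\geq Cn$, then $N_a\sub Q_n\cap R_n$.
\end{la}
\begin{proof}
The first assertion follows from Lemma~\ref{estim}\,(a). Under the bijection
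$A/A_n\to K/Q_n$, conjugation by $m_a$ becomes left translation. By
Lemma~\ref{estim}\,(b), $m_a$ lies in the kernel of the action of $K$ on
$K/Q_n$. Hence $N_a\sub Q_n$, and $N_a\sub R_n$ by symmetry.
\end{proof}

\begin{la}\label{gain}
Let $\kappa:=pC^2$. For each $k\geq\kappa$, we have
\[
[Q_k,B]\sub Q_{k+\lfloor k/\kappa\rfloor}\qquad\mbox{and}\qquad
[R_k,A]\sub R_{k+\lfloor k/\kappa\rfloor}.
\]
\end{la}
\begin{proof}
Put $n:=\lfloor k/\kappa\rfloor$ and choose $a$ with $Cn\leq p^a<pCn$. Then
$B_k\sub B_{Cp^a}\sub N_a\sub Q_n$. Let $x\in A_k$ and $b\in B$. The element
$\alpha^{-k}(x^{-1}b^{-1}x)$ is an $A$-conjugate of an element of~$B_k$, so it
lies in $N_a\sub\alpha^n(K)$. Hence
$x^{-1}b^{-1}x\in K\cap\alpha^{k+n}(K)=Q_{k+n}$. Each element of $Q_k$ has the
form $xy$ with $x\in A_k$ and $y\in P$, and
\[
[xy,b]\;=\;y^{-1}(x^{-1}b^{-1}x)\,yb\;\in\; Q_{k+n}
\]
because $P\sub Q_{k+n}$. The second inclusion holds by symmetry.
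\end{proof}

\section{A just infinite normal subgroup}\label{secji}
Let $L$ be the subgroup generated by $A$ and~$B$. It is non-trivial and normal
in~$K$. For $c\in\N$, let $L_c$ be the normal closure of $A_c\cup B_c$ in~$K$.
By hypothesis, a non-trivial closed normal subgroup of~$K$ is never virtually
soluble. In particular, it is infinite.

\begin{la}\label{L}
$L$ has an open pro-$p$-subgroup, and each $L_c$ is open in~$L$.
\end{la}
\begin{proof}
The centralizer $Z$ of $L$ in~$M$ is normal in~$K$. The normal subgroup
$L\cap Z$ is abelian and thus trivial. The group $M$ acts $\pow{s}$-linearly on
the lattices $\Lambda_i$ belonging to $A$ and to~$B$. An open subgroup of~$M$
acts trivially on all $\Lambda_i/s\Lambda_i$, hence on all
$s^j\Lambda_i/s^{j+1}\Lambda_i$, and so it induces pro-$p$-groups of
automorphisms of $A$ and~$B$. Therefore $M/Z$ and $P/Z$ are virtually pro-$p$.
Since $K=AP$, the orders of the finite quotients of $K/Z$ have bounded
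$p'$-part. Thus $K/Z$ is virtually pro-$p$, and so is~$L$.

In $K/L_c$, the images of $A$ and $B$ are finite. They are normalized by the
image of~$M$, which has finite index because it equals the image of
$Q_c\cap R_c$. So $L/L_c$ is generated by a finite, conjugation invariant set of
torsion elements. It is finite by Dietzmann's Lemma \cite[14.5.7]{Rob}.
\end{proof}

\begin{prop}\label{S}
$K$ has an infinite, closed, normal pro-$p$-subgroup $S$ with the following
properties:
\begin{itemize}
\item[\rm(a)]
Every non-trivial closed subgroup of $S$ which is normal in $K$ is open in~$S$.
In particular, each $\gamma_n:=\gamma_n(S)$ is open in~$S$.
\item[\rm(b)]
$S$ is generated by finitely many elements of the form $u^{-1}v$, where $u$ and
$v$ are $K$-conjugates of~$m$.
\item[\rm(c)]
$S$ is not a $p$-adic Lie group.
\end{itemize}
\end{prop}
\begin{proof}
For a closed normal subgroup $J$ of~$K$, put $J^+:=A\cap JP$ and
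$J^-:=B\cap J$. These are closed $T$-invariant subgroups, and $JP=J^+P$. Among
the non-trivial closed pro-$p$-subgroups of~$L$ which are normal in~$K$, choose
$J$ such that $\rk(J^+)+\rk(J^-)$ is minimal. Let $H\leq J$ be any non-trivial
closed subgroup which is normal in~$K$. By Lemma~\ref{estim}\,(d), the indices
$[J^+:H^+]$ and $[J^-:H^-]$ are finite.\vspace{.5mm}

{\bf Step~1.} \emph{The centralizer of $m$ in $J/H$ is open.}
The index $[J:H(J\cap P)]=[JP:HP]=[J^+:H^+]$ is finite. For $x\in J\cap P$ we
have $[m,x]\in J^-$, since $m$ is central in $P/B$. As $J^-/H^-$ is finite, $m$
has only finitely many $(J\cap P)$-conjugates modulo~$H$. The assertion
follows.\vspace{.5mm}

{\bf Step~2.} \emph{The commutator subgroup of $J/H$ is finite.}
By Step~1, $m$ centralizes an open subgroup $O$ of $J/H$ which is normal
in~$K/H$. Some $m_a$ also centralizes the finite group $(J/H)/O$. Then $N_a$
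centralizes both $O$ and $(J/H)/O$, whence $[N_a,N_a]$ centralizes $J/H$. Put
$c:=Cp^a$. The group $[N_a,N_a]$ contains the commutators of $m_a^{-1}$ with the
elements of $A_c$ and~$B_c$. Applying $\alpha^{\pm c}$ to
Lemma~\ref{estim}\,(a), we see that it contains $A_{2c}$ and~$B_{2c}$, and
thus~$L_{2c}$. By Lemma~\ref{L}, the centre of $J/H$ is open, and Schur's
Theorem \cite[10.1.4]{Rob} applies.\vspace{.5mm}

{\bf Step~3.} By Step~2, every non-trivial closed subgroup of $[J,J]$ which is
normal in~$K$ is open in $[J,J]$. Let $S$ be the normal closure in~$K$ of the
elements $[x,m]=(x^{-1}mx)^{-1}m$ with $x\in[J,J]$. If $S$ were trivial, then
$N_0\supseteq L_C$ would centralize $[J,J]$, and $[J,J]$ would be virtually
abelian, hence trivial. This is impossible as $J$ is not abelian. So $S\neq1$.
Since $S$ is not soluble, $\Phi(S)$ and all $\gamma_n$ are non-trivial, and we
obtain~(a). As $\Phi(S)$ is open, every generating set of~$S$ contains a finite
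one, which gives~(b).

Suppose that $S$ is a $p$-adic Lie group. The compact torsion groups $A$ and $B$
have finite images in the automorphism group of its Lie algebra. Thus some $L_c$
acts trivially on the Lie algebra, and so does the open subgroup $S\cap L_c$
of~$S$. Then $S$ is virtually abelian, a contradiction.
\end{proof}
We fix such a group $S$, and let $D_n$ and $I$ refer to it. Choose $a_0$ such
that $m_{a_0}$ centralizes $S/\Phi(S)$. The next lemma compares the groups $N_a$
with the lower central series of~$S$.

\begin{la}\label{growth}
There are $C_1,C_2\in\N$ with the following properties:
\begin{itemize}
\item[\rm(a)]
$[S:S\cap N_a]\leq p^{C_1p^a}$ for all $a\in\N_0$.
\item[\rm(b)]
$\gamma_{C_2n}\sub Q_n\cap R_n$ for all $n\in\N$.
\item[\rm(c)]
If $a>a_0$ and $n:=p^{a-a_0}$, then $\gamma_{n-1}\not\sub N_aD_n$.
\end{itemize}
\end{la}
\begin{proof}
(a) Put $c:=Cp^a$ and $\Delta:=[A:A_1][B:B_1]$. The subgroup $A_cMB_c$ has index
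at most $\Delta^c$ in~$K$, and it centralizes $m$ modulo~$N_a$ by
Lemma~\ref{sandwich}. So $m$ has at most $\Delta^c$ conjugates in $K/N_a$. If
$x_1,\ldots,x_l$ are generators as in Proposition~\ref{S}\,(b), each of them has
at most $\Delta^{2c}$ conjugates in $K/N_a$. Proposition~\ref{prop}\,(a) gives
$[S:S\cap N_a]\leq[S:\gamma_2]\,\Delta^{2cl}$.

(b) Choose $a$ with $Cn\leq p^a<pCn$. By (a), the $p$-group $S/(S\cap N_a)$ has
class less than $pCC_1n$. Now use Lemma~\ref{sandwich}.

(c) Let $\theta$ be the automorphism of $\pow{S}$ induced by~$m_{a_0}$. It acts
trivially on $I/I^2$, whence $(\theta-1)I^j\sub I^{j+1}$ for all~$j$. So
$\theta^n-1=(\theta-1)^n$ maps $I$ into $I^{n+1}$, which means that $m_a$
centralizes $S/D_{n+1}$. Hence $N_aD_n$ centralizes $S/D_{n+1}$. If this group
contained $\gamma_{n-1}$, we would have $\gamma_n\sub D_{n+1}$, contrary to
Propositions \ref{prop}\,(b) and~\ref{S}\,(c).
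\end{proof}

\section{A substitute for the Lie algebra}\label{secmod}
By a \emph{module} we mean a profinite $\F_p$-vector space with a continuous
linear action of~$K$. Submodules are closed. For a module $X$ and $H\leq K$, we
let $[X,H]$ be the closed span of the vectors $hx-x$ with $h\in H$, $x\in X$,
and we write $[X,{}_eH]$ for the $e$-fold iterate. A module is \emph{just
infinite} if it is infinite and each non-zero submodule is open. Through the
action of~$T$, each module is also an $\pow{s}$-module.

\begin{prop}\label{module}
There is a just infinite module $W$ such that:
\begin{itemize}
\item[\rm(a)]
$S$ acts faithfully on each non-zero submodule of~$W$.
\item[\rm(b)]
$[W,{}_eA]=[W,{}_eB]=0$ for some $e\in\N$.
\item[\rm(c)]
There are closed $P$-invariant subspaces $W''\sub W'\sub W$ such that
$[W',B]\sub W''$, and $W/W'$ and $W''$ are finitely generated over $\pow{s}$.
\end{itemize}
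\end{prop}
\begin{proof}
{\bf Step~1.} \emph{Finite approximations.}
Let $a$ be large and $n:=p^{a-a_0}$. A bar denotes images in
$\wb{K}:=K/N_aD_n$, and we put $\Gamma_j:=\wb{\gamma_j}$. By
Lemma~\ref{growth}, $\Gamma_1$ has order at most $p^{C_1p^{a_0}n}$, and
\[
\Gamma_1>\Gamma_2>\cdots>\Gamma_{n-1}>\Gamma_n=1 .
\]
Hence there is $k$ with $n/2\leq k\leq 3n/4$ and
$[\Gamma_k:\Gamma_{k+1}]\leq p^d$, where $d:=5C_1p^{a_0}$. Put $V_a:=\Gamma_k$.
Since $[\gamma_k,\gamma_k]\gamma_k^p\sub D_{2k}\sub D_n$, the group $V_a$ is
elementary abelian, and so it is a module under conjugation. We have
$[V_a,{}_rS]=\Gamma_{k+r}$. Thus $V_a$ is generated by $d$ elements under~$S$,
and $V_a/[V_a,{}_rS]$ has at least $p^r$ elements if $r\leq n/4$.\vspace{.5mm}

{\bf Step~2.} \emph{Bounds independent of~$a$.}
Put $V_a':=V_a\cap\wb{P}$ and $V_a'':=V_a\cap\wb{B}$. These subspaces are
$P$-invariant, and $[V_a',B]\sub V_a''$.

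By Lemma~\ref{growth}\,(b), $\gamma_k\sub Q_h$ for
$h:=\lfloor n/(2C_2)\rfloor$, and $h\geq\kappa$ as $a$ is large. By
Lemma~\ref{gain}, each commutator with $B$ multiplies the subscript of~$Q$ by at
least $1+1/(2\kappa)$. The ratio $Cp^a/h$ is bounded. So there is $j$,
independent of~$a$, such that the $j$-fold commutator of $\gamma_k$ with~$B$
lies in $Q_{Cp^a}$. By Lemma~\ref{sandwich}, the image of $Q_{Cp^a}$
is~$\wb{P}$. Hence
\[
[V_a,{}_jB]\sub V_a'\qquad\mbox{and}\qquad
[V_a,{}_{j+1}B]\sub V_a''\sub\wb{B}.
\]
As $B$ is nilpotent, $[V_a,{}_eB]=0$ for some $e$ independent of~$a$. By
symmetry we may assume that also $[V_a,{}_eA]=0$.

The quotient $V_a/V_a'$ embeds $T$-equivariantly in the set
$\wb{K}/\wb{P}\cong A/Y$, where $Y:=A\cap N_aD_nP$ is open and $T$-invariant.
Likewise, $V_a''$ lies in $\wb{B}\cong B/(B\cap N_aD_n)$. By
Lemma~\ref{estim}\,(c), the kernel of~$s$ on each of the finite groups
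$V_a/V_a'$ and $V_a''$ has at most $C$ elements, and hence so has the cokernel.
Both groups are therefore generated by $C$ elements over
$\pow{s}$.\vspace{.5mm}

{\bf Step~3.} \emph{Passage to the limit.}
Fix $r\in\N$. The modules $V_a/[V_a,{}_rS]$ have bounded order, because $S$ is
finitely generated and $V_a$ is generated by $d$ elements. By
Proposition~\ref{prop}\,(c), the centralizer in~$K$ of the finite group
$S/\gamma_{r+1}$ acts trivially on all of them. Their ultraproduct $V^{(r)}$
along a fixed free ultrafilter on the indices~$a$ is thus a finite module, with
at least $p^r$ elements. The natural maps $V^{(r+1)}\to V^{(r)}$ are surjective.
Let $V$ be the projective limit, and form $V''\sub V'\sub V$ in the same way
from the images of $V_a''$ and~$V_a'$. The inclusions and the bounds of Steps~1
and~2 hold in each $V^{(r)}$, and so they hold in~$V$. Thus $V$ is infinite, it
is finitely generated over $\pow{S}$, and it satisfies (b)
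and~(c).\vspace{.5mm}

{\bf Step~4.} \emph{A just infinite quotient.}
As $S$ and $V$ are finitely generated, each $[V,{}_rS]$ is open. Every open
submodule $X$ contains one of these, whence $[X,S]$ is open and $X$ is finitely
generated over $\pow{S}$. If the union of a chain of submodules is dense in an
open submodule~$X$, then one member maps onto $X/[X,S]$ and thus equals~$X$, by
Nakayama's Lemma. By Zorn's Lemma, $V$ has a maximal non-open submodule. The
quotient $W$ by this submodule is just infinite, and it inherits (b) and~(c).

A non-zero submodule of $W$ is infinite and finitely generated over $\pow{S}$.
The kernel of the action of~$S$ on it is therefore not open, and is trivial by
Proposition~\ref{S}\,(a). This proves~(a).
\end{proof}

\section{Construction of the field}\label{secfield}
We now find a topologically nilpotent, injective endomorphism of an open
submodule of~$W$. The method is borrowed from highest weight theory, where an
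irreducible module is recovered from the action of a Levi subgroup on the
vectors fixed by the unipotent radical (cf.~\cite{Cur} for the case of finite
groups).

\begin{la}\label{separated}
$W$ has an open submodule $X$ such that neither $[X,A]$ nor $[X,B]$ contains a
non-zero submodule.
\end{la}
\begin{proof}
Suppose that $[X,B]$ contains a non-zero submodule for each open submodule~$X$.
Starting from $X_0:=W$, we then find open submodules $X_{i+1}\sub[X_i,B]$. But
$X_e\sub[W,{}_eB]=0$, which is absurd. So some open submodule has the required
property for~$B$, and likewise some open submodule has it for~$A$. Their
intersection has both properties.
\end{proof}
We fix such a module $X$. It is again just infinite.

\begin{la}\label{weight}
Let $E\sub X$ be a non-zero, closed, $M$-invariant subspace which is fixed
pointwise by~$A$ or by~$B$. Let $X_E$ be the submodule generated by~$E$.
\begin{itemize}
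\item[\rm(a)]
$E$ is infinite.
\item[\rm(b)]
If $sE\neq0$, then $X_E$ has a continuous endomorphism $\sigma$ commuting
with~$K$ which makes $X_E$ a free $\pow{\sigma}$-module of finite rank.
\end{itemize}
\end{la}
\begin{proof}
As $K=BMA=AMB$, the two cases are alike, and we assume that $A$ fixes~$E$. Let
$\pi\colon X\to X/[X,B]$ be the quotient map. It is $M$-equivariant. If
$k=byx\in K$ with $b\in B$, $y\in M$ and $x\in A$, then
\begin{equation}\label{coeff}
\pi(kv)\;=\;y\,\pi(v)\qquad\mbox{for all $v\in E$.}
\end{equation}
Consider the continuous linear map
\[
\iota\colon X\to\prod_{k\in K}X/[X,B],\qquad
\iota(v):=(\pi(kv))_{k\in K}.
\]
It is equivariant if $K$ acts on the product by right translation of the
indices. Its kernel is a submodule contained in $[X,B]$, hence zero. So $\iota$
is a homeomorphism onto its image.

(a) Suppose that $E$ is finite, and let $v\in E$. By (\ref{coeff}), the
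continuous map $k\mapsto\pi(kv)$ takes its values in the finite set $\pi(E)$. It
is therefore invariant under right translation by an open subgroup of~$K$, and
this subgroup fixes~$v$. Hence $KE$ is finite, and so is its span~$X_E$. But
$X_E$ is open in the infinite module~$X$.

(b) Let $\tilde\sigma$ be the operator on the product which applies $s$ to each
coordinate. It commutes with~$K$, and its powers tend to~$0$ uniformly. Since
$m$ is central in~$M$, equation (\ref{coeff}) gives $s\,\pi(kv)=\pi(ksv)$ for
all $k\in K$ and $v\in E$. Consequently
\[
\tilde\sigma(\iota(kv))\;=\;\iota(ksv)\qquad
\mbox{for all $k\in K$ and $v\in E$.}
\]
Thus $\tilde\sigma$ preserves $\iota(X_E)$, and it induces a continuous,
topologically nilpotent endomorphism $\sigma$ of $X_E$ which commutes with~$K$
and agrees with $s$ on~$E$. The submodule $\sigma(X_E)$ is non-zero, hence open
and infinite. Therefore the submodule $\ker\sigma$ is not open, and it is zero.
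As $X_E/\sigma(X_E)$ is finite, the compact $\pow{\sigma}$-module $X_E$ is
finitely generated. As $\sigma$ is injective, it is free.
\end{proof}
{\bf Proof of Theorem~C.}
Let $X^A$ and $X^B$ be the spaces of fixed vectors of $A$ and $B$ in~$X$. They
are closed and $M$-invariant, and they are non-zero by
Proposition~\ref{module}\,(b). We claim that $s$ does not vanish on both.

Suppose that it does. A closed subspace of a finitely generated
$\pow{s}$-module which is annihilated by~$s$ is finite. So $X^B\cap W''$ is
finite, and hence zero by Lemma~\ref{weight}\,(a). As $B$ acts nilpotently on
$X\cap W''$, it follows that $X\cap W''=0$. Since $[W',B]\sub W''$, the group
$B$ then fixes $X\cap W'$ pointwise. On the other hand, $X^A$ is infinite by
Lemma~\ref{weight}\,(a), while its image in $W/W'$ is finite. Hence
$X^A\cap W'\neq0$. This space is $M$-invariant and fixed by $A$ and~$B$. It is
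thus a non-zero submodule on which $L\supseteq S$ acts trivially, contradicting
Proposition~\ref{module}\,(a).

So Lemma~\ref{weight}\,(b) applies with $E=X^A$ or $E=X^B$. The action of $K$ on
$X_E$ is a continuous homomorphism $K\to\GL_d(\pow{\sigma})$, for some~$d$. It
is injective on~$S$, by Proposition~\ref{module}\,(a).\Punkt

\section{From a normal subgroup to the whole group}\label{secglob}
The following argument is related to the proof in~\cite{CRW} that hereditarily
just infinite, locally normal subgroups of groups in~$\cS$ are commensurated.

\begin{prop}\label{global}
Let $G\in\cS$, let $K\leq G$ be compact and open, and let
$\rho\colon K\to\GL_d(\K)$ be a continuous representation over a local field. If
$\rho$ is injective on a non-trivial closed normal subgroup $S$ of~$K$, then
$\rho$ is injective. Hence $G$ is a simple algebraic group over a local field of
the same characteristic as~$\K$.
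\end{prop}
\begin{proof}
Let ${\mathcal N}$ be the set of non-trivial locally normal subgroups of~$G$. By
Proposition~\ref{classS}\,(a), its members are infinite and have trivial
centre.\vspace{.5mm}

{\bf Step~1.} \emph{If $J_1,J_2\in{\mathcal N}$ and $J_1\cap J_2=1$, then $J_1$
centralizes a member of~${\mathcal N}$ contained in~$J_2$.}
Choose a compact, open subgroup $O$ which normalizes $J_1$ and $J_2$ and is
normalized by~$J_1$. Put $J_i':=J_i\cap O\in{\mathcal N}$. Then
$[J_1,J_2']\sub J_1'$ and $[J_1',J_2']\sub J_1\cap J_2=1$. It follows that
$[J_1,J_2']\sub Z(J_1')=1$.\vspace{.5mm}

{\bf Step~2.}
Among the members of ${\mathcal N}$ contained in~$S$, choose $J$ such that the
$\K$-linear span $R$ of $\rho(J)$ has minimal dimension. Let ${\mathcal N}_J$ be
the set of members of~${\mathcal N}$ contained in~$J$. For each
$J'\in{\mathcal N}_J$, the span of $\rho(J')$ is~$R$. The algebra $R$ is not
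commutative, since $\rho$ is injective on~$J$. By Step~1, any two members of
${\mathcal N}_J$ therefore meet non-trivially, and ${\mathcal N}_J$ is closed
under finite intersections.\vspace{.5mm}

{\bf Step~3.} \emph{Each conjugate of $J$ meets $J$ non-trivially.}
By Step~2, meeting non-trivially is an equivalence relation on the conjugates
of~$J$. The group $G$ permutes the classes transitively, with open stabilizers.
Now $J$ fixes its own class, and it fixes every other class by Step~1. The
kernel of the action is thus a non-trivial closed normal subgroup of~$G$. So it
is~$G$, and there is only one class.\vspace{.5mm}

{\bf Step~4.}
Let $H$ be the set of elements of~$G$ which centralize some member of
${\mathcal N}_J$. By Step~2, $H$ is a subgroup. If $J'\in{\mathcal N}_J$ and
$g\in G$, then $gJ'g^{-1}$ meets $J\cap gJg^{-1}$ non-trivially, by Step~3 and
by Step~2 transported to $gJg^{-1}$. Hence $H$ is normal in~$G$. It contains
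$\ker\rho$, because $[\ker\rho,S]\sub S\cap\ker\rho=1$.

Suppose that $\ker\rho\neq1$. Then $H$ is dense in~$G$, and $H\cap K$ is dense
in~$K$. But $\rho(H\cap K)$ centralizes~$R$, by Step~2. So $\rho(K)$
centralizes~$R$, and $R$ is commutative, a contradiction. The final assertion is
Proposition~\ref{classS}\,(b).
\end{proof}

\section{Proof of the characterizations}\label{secmain}
{\bf Necessity of the conditions in Theorems A and~B.}
Let $G={\bf H}(\K)/Z$, where $Z$ is the finite centre of ${\bf H}(\K)$. As
${\bf H}$ is isotropic, it has a non-trivial cocharacter $\lambda$ defined
over~$\K$. Embed ${\bf H}$ in some $\GL_n$ such that
$\lambda(u)=\diag(u^{w_1},\ldots,u^{w_n})$. Conjugation by $\lambda(u)$
multiplies the $(i,j)$-entry of a matrix by $u^{w_i-w_j}$. Let $\varpi$ be a
uniformizer of~$\K$ and $g:=\lambda(\varpi)$. In ${\bf H}(\K)$, the group
$\lev(g)$ is the centralizer of~$\lambda$, and $\con(g^{\pm1})$ consists of
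those $x$ for which $x-1$ has non-zero entries only where $\pm(w_i-w_j)>0$.
These are the groups of $\K$-points of the unipotent radicals of two opposite,
proper parabolic subgroups. They are closed and non-trivial. They are
torsion-free in characteristic~$0$ and torsion groups in characteristic~$p$.

In characteristic~$p$, the group $(1+\varpi)^{\Z_p}\cong\Z_p$ contains no
non-trivial root of unity. Its image $T$ under $\lambda$ is therefore isomorphic
to~$\Z_p$ and acts freely on $\con(g^{\pm1})$, and it is central in $\lev(g)$.
The quotient map ${\bf H}(\K)\to G$ is proper and a local isomorphism. It maps
$\con(g^{\pm1})$ isomorphically onto $\con((gZ)^{\pm1})$, maps $\lev(g)$ onto
$\lev(gZ)$, and is injective on~$T$. So $gZ$ has the required
properties.\Punkt\\[3mm]
{\bf Sufficiency in Theorem~A.}
Assume (b), and let $\alpha$ be conjugation by~$g$. Since $g\in\lev(g)$, the
automorphism $\alpha$ fixes $T$ pointwise. By Proposition~\ref{classS}\,(a), the
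hypotheses of Theorem~C are satisfied, and Proposition~\ref{global}
gives~(a).\Punkt\\[3mm]
{\bf Sufficiency in Theorem~B.}
Let $K=AMB$ be as in Proposition~\ref{cell}, for conjugation by~$g$. Let $L$ be
generated by $A$ and~$B$, and let $Z$ now denote the centralizer of $L$ in~$M$.
Both are normal in~$K$. By Proposition~\ref{classS}\,(a), $L$ is infinite and
$L\cap Z=1$.

By Proposition~\ref{gw}\,(c), each of $A$ and $B$ is a direct product of
pro-$p$-groups of finite rank, for finitely many primes~$p$. The automorphism
group of such a factor is virtually a pro-$p$-group of finite rank
\cite[Theorem~5.7]{DMS}. Since $M/Z$ embeds in $\Aut(A)\times\Aut(B)$, the group
$MB/Z$ has finite rank and involves only finitely many primes. Hence also
$K/Z=(AZ/Z)(MB/Z)$ involves only finitely many primes. For each of them, some
Sylow subgroup $\Sigma_p$ of $K/Z$ is a product of Sylow subgroups of the two
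factors, by \cite[Corollary~1.3.3]{AFG} and compactness. A pro-$p$-group has
finite rank if and only if it is a product of finitely many procyclic subgroups
\cite[Theorem~3.17]{DMS}. So $\Sigma_p$ has finite rank.

In particular, there is an open normal subgroup $O$ of $K/Z$ such that
$O\cap\Sigma_p\sub\Phi(\Sigma_p)$ for all~$p$. By Tate's Theorem
\cite[IV.4.7]{Hup}, the finite quotients of $O$ are $p$-nilpotent for all~$p$,
and thus $O$ is pronilpotent. Identify $L$ with its image in $K/Z$, and let $S$
be a non-trivial Sylow subgroup of $L\cap O$. It is a $p$-adic Lie group for
some~$p$, and it is normal in~$K$. Let $\rho$ be the representation of~$K$ on
the Lie algebra of~$S$. The locally normal subgroup $S\cap\ker\rho$ has an
abelian Lie algebra, so it is virtually abelian and therefore trivial. Now
Proposition~\ref{global} applies, with $\K=\Q_p$.\Punkt

\end{document}
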